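\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathrm{E}}
\renewcommand{\P}{\mathrm{P}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem*{OP}{Open Problem}
\numberwithin{equation}{section}

\title{\bf Strong solutions of parabolic SPDEs\\ with a measurable noise coefficient}
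\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equation
\[
\partial_tu=\tfrac12\Delta u+\sigma(u)\eta\qquad\text{on }(0,\infty)\times\R^d,\quad d\ge3,
\]
for the noises with which Chen, Huang, Khoshnevisan and Kim produced solutions that blow up in every open set. We prove that, for these noises, $\sigma$ needs no regularity at all. For every Borel function $\sigma$ that lies between two positive constants, the equation has a strong solution. This solution is the limit of all Lipschitz approximations, and it is the only solution that admits a local linearization. It depends continuously, in $L^1(\P)$, on $1/\sigma$ in the weak-$*$ topology. In particular, a rapidly oscillating coefficient homogenizes to its harmonic mean, with the same realization of the noise. Both strong existence and strong homogenization fail for one-dimensional It\^o equations.\\

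\noindent{\it Keywords.} Stochastic heat equation, measurable coefficients, strong solutions, regularization by noise, homogenization.\\
{\it AMS subject classification.} Primary 60H15; Secondary 35R60, 60H50.
\end{abstract}

\section{Introduction}

Let $d\ge3$, let $u_0:\R^d\to\R$ be bounded and Borel measurable, and consider
\begin{equation}\label{SHE}
\partial_tu(t,x)=\tfrac12\Delta u(t,x)+\sigma(u(t,x))\,\eta(t,x),\qquad u(0)=u_0.
\end{equation}
Here $\eta$ is a centered Gaussian noise with covariance $\delta_0(t-s)f(x-y)$, where $f$ is nonnegative and positive semi-definite. Dalang \cite{Dalang} proved that \eqref{SHE} is well posed when $\sigma$ is Lipschitz continuous and $\int\widehat f(\xi)(1+\|\xi\|^2)^{-1}\d\xi<\infty$.

Chen, Huang, Khoshnevisan and Kim \cite{CHKK} found that the solution is extremely irregular near the boundary of Dalang's condition. Their correlation functions are bounded outside every neighborhood of the origin and satisfy
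\begin{equation}\label{f}
f(x)\asymp\|x\|^{-2}\left[\log(1/\|x\|)\right]^{-\alpha}\quad\text{for }0<\|x\|\le1/\e,\qquad\text{where }1<\alpha<2.
\end{equation}
These two properties are our standing assumptions on $f$. An example in every dimension $d\ge3$ is $f(x)=\int_0^{1/\e}\exp(-\|x\|^2/s)\,s^{-2}[\log(1/s)]^{-\alpha}\,\d s$.

\begin{theorem}[{\cite[Theorem 3]{CHKK}}]\label{th:CHKK}
Let $d=3$, and let $\sigma$ be Lipschitz continuous with $0<\inf\sigma\le\sup\sigma<\infty$. There are correlation functions as in \eqref{f} such that, for each $t>0$ and $x\in\R^3$, the function $u(t)$ almost surely has infinite oscillation at $x$.
\end{theorem}

Our aim is to show that a noise this rough makes the regularity of $\sigma$ unnecessary. Fix $0<m\le M<\infty$, and let $\Sigma$ be the set of \emph{all Borel functions} $\sigma:\R\to[m,M]$. Let $Z$ solve \eqref{SHE} with $\sigma\equiv1$ and $u_0\equiv0$. Given $\sigma\in\Sigma$ and a solution $u$, put
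\[
F(y):=\int_0^y\frac{\d y'}{\sigma(y')},\qquad w:=F(u)-Z.
\]
The increments of $Z$ over a time $h$ have size $[\log(1/h)]^{-(\alpha-1)/2}$. We call $u$ \emph{tame} if the increments of $w$ are of smaller order. More precisely, there must exist $\beta>(\alpha-1)/2$ such that, for all $p\ge2$ and $0<t_0<t_1<\infty$,
\begin{equation}\label{tame}
\sup_{0<h<1/\e}\ \sup_{t\in[t_0,t_1]}\ \sup_{x\in\R^d}\ [\log(1/h)]^{\beta}\,\|w(t+h,x)-w(t,x)\|_p<\infty.
\end{equation}
This is a form of the local linearization $\nabla u\approx\sigma(u)\nabla Z$ of \cite[\S5]{CHKK} that is suited to discontinuous $\sigma$. It is in the spirit of controlled rough paths \cite{Gubinelli}. The following are our main results.

\begin{theorem}\label{th:main}
For every $\sigma\in\Sigma$, equation \eqref{SHE} has a tame strong solution $u^\sigma$. Every tame solution that is driven by the same noise, on any filtered probability space, is a modification of $u^\sigma$. If $\sigma$ is H\"older continuous of some positive order, then every solution is tame.
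\end{theorem}

For $\sigma,\tilde\sigma\in\Sigma$ define
\[
\dist(\sigma,\tilde\sigma):=\sup_{y\in\R}\frac1{1+y^2}\left|\int_0^y\Big(\frac1{\sigma(y')}-\frac1{\tilde\sigma(y')}\Big)\d y'\right|.
\]
Thus $\dist(\sigma_i,\sigma)\to0$ if and only if $1/\sigma_i\to1/\sigma$ weak-$*$ in $L^\infty(\R)$.

\begin{theorem}\label{th:stab}
For all $\lambda\in(0,1)$ and $t_1>0$ there is a finite constant $C$ such that
\[
\sup_{t\le t_1}\sup_{x\in\R^d}\E|u^\sigma(t,x)-u^{\tilde\sigma}(t,x)|\le C\dist(\sigma,\tilde\sigma)^\lambda\qquad\text{for all }\sigma,\tilde\sigma\in\Sigma.
\]
In particular, let $\sigma\in\Sigma$ have period one, and put $\sigma_\varepsilon:=\sigma(\cdot/\varepsilon)$ and $\bar\sigma:=(\int_0^1\d y/\sigma(y))^{-1}$. With $P_t$ denoting the heat semigroup,
\[
\sup_{t\le t_1}\sup_{x\in\R^d}\E\left|u^{\sigma_\varepsilon}(t,x)-P_tu_0(x)-\bar\sigma Z(t,x)\right|=O(\varepsilon^\lambda).
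\]
\end{theorem}

\begin{theorem}\label{th:structure}
For every $\sigma\in\Sigma$, the field $w=F(u^\sigma)-Z$ has a continuous modification on $(0,\infty)\times\R^d$. Moreover, $u^\sigma(t,x)$ has a bounded density for all $t>0$ and $x\in\R^d$.
\end{theorem}

Since $F$ is bi-Lipschitz, $u^\sigma=F^{-1}(Z+w)$ has infinite oscillation exactly where $Z$ does. Therefore Theorem \ref{th:CHKK} remains true, for $u^\sigma$, when the Lipschitz hypothesis is deleted.

The contrast with It\^o's equation $\d X=\sigma(X)\,\d B$ is sharp. Barlow \cite{Barlow} constructed continuous coefficients, bounded between positive constants, for which that equation has no strong solution. And if $\sigma$ is periodic and not a.e.\ constant, then the solutions for $\sigma_\varepsilon$ converge in law but not in probability.

The earlier strong existence theorems for \eqref{SHE} that we know of require at least H\"older continuity of order $1/2$. For space-time white noise, pathwise uniqueness holds above order $3/4$ by Mytnik and Perkins \cite{MP}, and at order $3/4$ by Li, Xiong and Yang \cite{LXY}. It fails below $3/4$ when $\sigma$ may vanish \cite{MMP}. For Riesz kernels $\|x\|^{-b}$ with $b<2\wedge d$, Rippl and Sturm \cite{RS}, improving on \cite{MPS}, require an order above $\frac12+\frac b4$. That threshold tends to one as the noise approaches the regime \eqref{f}. For nondegenerate coefficients, Han \cite{Han} recently proved uniqueness \emph{in law} at every positive H\"older order, for white noise on the circle. None of these results gives a strong solution for a general continuous $\sigma\in\Sigma$, let alone a measurable one.

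The existence and stability statements above are unconditional. For general $\sigma\in\Sigma$, however, we prove uniqueness only among tame solutions.

\begin{OP}
Is there a $\sigma\in\Sigma$ for which \eqref{SHE} has a solution that is not tame?
\end{OP}

Here is the idea of the proof. Let $q(r):=\E[Z(r,0)^2]$. The martingale $U_r=\E[u(t,x)\mid\cF_{t-r}]$ feels $\sigma(u)$ only through a spatial average at scale $\sqrt r$. We show that this average is close to a smooth function $J_{q(r)}(U_r)$, where $\partial_vJ=\frac12J^2J''$ and $J_0=\sigma$. At $r=\e^{-k}$ the error is about $k^{-1/2}$, uniformly in $\sigma\in\Sigma$. Comparing two solutions costs one more derivative of $J$, that is, a factor $q(r)^{-1/2}\asymp k^{(\alpha-1)/2}$. The product of the two tends to zero precisely when $\alpha<2$.

The equation for $J$ was found by Dunlap, Hairer and Li \cite{DHL}, who studied a weak-coupling limit in law for the kernel $\|x\|^{-2}$ and Lipschitz $\sigma$. See \cite{DG,DGr} for its two-dimensional predecessors. We solve it by a classical hodograph transformation \cite{BK}, whose probabilistic form is Bass's martingale \cite{Bass}. It\^o expansions along $U_r$, combined with spatial cancellation, also appear in \cite{Han}. Our passage from short to long times by summing $L^1$ errors is close to the method of \cite{LXY}. The main new estimates are Propositions \ref{pr:linear}, \ref{pr:small} and \ref{pr:short}.

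We end the Introduction with some conventions. We write $g_t$ for the heat kernel, $P_t\varphi:=g_t*\varphi$, $\ell(r):=\log(1/r)$, and $\|\cdot\|_p$ for the norm of $L^p(\P)$, where $p\ge2$. The noise is adapted to a filtration $(\cF_t)$, and its increments after time $t$ are independent of $\cF_t$. A \emph{solution} is a predictable random field that satisfies
\begin{equation}\label{mild}
u(t,x)=P_tu_0(x)+\int_{(0,t)\times\R^d}g_{t-s}(x-y)\,a(s,y)\,\eta(\d s\,\d y)
\end{equation}
with $a=\sigma(u)$, in the sense of \cite{Dalang,Walsh}. It is \emph{strong} if it is adapted to the completed filtration of $\eta$. We always use jointly measurable versions.

Implied constants may depend on $d,f,m,M$, on the constant $B$ in \eqref{data}, and on fixed exponents. Unless we say otherwise, they do not depend on $\sigma\in\Sigma$. When a factor $\sqrt p$ is displayed, they do not depend on $p$. ``BDG'' refers to the Burkholder--Davis--Gundy inequality for continuous Hilbert-space-valued martingales, whose constant is $O(\sqrt p)$.

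\section{An exactly solvable nonlinear heat equation}

Fix $\sigma\in\Sigma$ and let $\Phi:=F^{-1}$, so that $\Phi'=\sigma\circ\Phi\in[m,M]$ a.e. Let $\xi$ be a standard normal variable. For $v>0$ define
\[
\Phi_v(b):=\E\Phi(b+\sqrt v\,\xi),\qquad F_v:=\Phi_v^{-1},\qquad J_v:=\Phi_v'\circ F_v,\qquad H_v:=J_v+2v\,\partial_vJ_v.
\]
Then $F_v'=1/J_v$, and $F_v\to F_0:=F$ uniformly as $v\downarrow0$. A tilde marks the objects that belong to a second coefficient $\tilde\sigma\in\Sigma$.

\begin{lemma}\label{lem:J}
We have $m\le J\le M$ and $m^2/M\le H\le M^2/m$, and
\begin{equation}\label{PDE}
\partial_vF=\tfrac12J^2F'',\qquad\partial_vJ=\tfrac12J^2J'',\qquad\partial_vH=\tfrac12J^2H''+JJ''H.
\end{equation}
Let $\varepsilon:=\dist(\sigma,\tilde\sigma)$. For $v\in(0,1]$ and integers $i,l\ge0$,
\begin{align}
|\partial_v^l\partial_y^iJ_v(y)|&\lesssim v^{-l-i/2},\label{J1}\\
|\partial_v^l\partial_y^iJ_v(y)-\partial_v^l\partial_y^i\tilde J_v(\tilde y)|&\lesssim v^{-l-(i+1)/2}\left(|y-\tilde y|+\varepsilon(1+y^2)\right),\label{J2}\\
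|F_v(y)-\tilde F_v(y)|&\lesssim\varepsilon(1+y^2).\label{J3}
\end{align}
If $\sigma$ is H\"older continuous of order $\gamma\le1$, then $\sup|J_v-\sigma|\le C_\sigma v^{\gamma/2}$.
\end{lemma}

\begin{proof}
Suppose that $\partial_v\psi=\frac12\psi''$, and let $\Psi_v:=\psi_v\circ F_v$. Differentiating $\psi_v=\Psi_v\circ\Phi_v$ gives $\partial_v\Psi=\frac12J^2\Psi''$. The choices $\psi_v(b)=b$ and $\psi_v=\Phi_v'$ yield the first two equations. The second equation is invariant under $J_v\mapsto\lambda J_{\lambda^2v}$, and differentiating at $\lambda=1$ yields the third.

Next, $H/J=1+vJJ''=1+v(\log\Phi_v')''\circ F_v$. The number $1+v(\log\Phi_v')''(b)$ is the variance of $\xi$ under the density $\Phi'(b+\sqrt v\xi)/\Phi_v'(b)$. That density takes values in $[m/M,M/m]$, and hence so does the variance. This proves the bounds on $H$.

By the chain rule, $v^{i/2}\partial_y^iJ_v(y)$ is a polynomial in $1/\Phi_v'(b)$ and the quantities $v^{(n-1)/2}\Phi_v^{(n)}(b)$, $n\ge1$, at $b=F_v(y)$. These are bounded, and have Lipschitz constant $O(v^{-1/2})$ in $b$. Also,
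\[
|\Phi(b)-\tilde\Phi(b)|\le M|\tilde F(\Phi(b))-F(\Phi(b))|\lesssim\varepsilon(1+b^2).
\]
Placing all derivatives on the Gaussian kernel, we get $|\Phi_v^{(n)}-\tilde\Phi_v^{(n)}|(b)\lesssim\varepsilon(1+b^2)v^{-n/2}$ for $n\ge0$. The case $n=0$ gives \eqref{J3}. Then \eqref{J1} and \eqref{J2} follow for $l=0$, and \eqref{PDE} extends them to $l>0$. The last assertion holds because $J_v(y)=\E\sigma(\Phi(F_v(y)+\sqrt v\xi))$ and $|\Phi(F_v(y))-y|\le M\sqrt v$.
\end{proof}

\section{Preliminary estimates}

\subsection{The kernel and spatial averaging}

We have $q'(r)=(g_{2r}*f)(0)$. Let $r\le\e^{-4}$. Considering $\|x\|\le r^{1/4}$ and $\|x\|>r^{1/4}$ separately, we see that
\begin{equation}\label{fbound}
f(x)\lesssim\ell(r)^{-\alpha}\left(\|x\|^{-2}+r^{-1}\right)\qquad\text{for all }x.
\end{equation}
Since $d\ge3$, we have $(g_r*\|\cdot\|^{-2})(x)\lesssim\min(r^{-1},\|x\|^{-2})$. Together with the lower bound in \eqref{f} on $\{\|x\|\asymp\sqrt r\}$, this gives
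\begin{equation}\label{q}
q'(r)\asymp r^{-1}\ell(r)^{-\alpha},\qquad q(r)\asymp\ell(r)^{1-\alpha},\qquad\sup_x(g_r*f)(x)\lesssim q'(r).
\end{equation}
Define the positive semi-definite form
\[
\la b,c\ra_{r,x}:=\frac1{q'(r)}\iint g_r(x-y)g_r(x-y')\,b(y)c(y')f(y-y')\,\d y\,\d y',
\]
and let $|\cdot|_{r,x}$ be its seminorm. Then $|1|_{r,x}=1$. Because $f\ge0$, we also have $|b|_{r,x}^2\le\la b^2,1\ra_{r,x}$. The next lemma says that this seminorm hardly sees the noise at scales finer than $r$.

\begin{lemma}\label{lem:dec}
Let $0<\tau'<\tau\le r\le\e^{-4}$ and $\tau\le t$. Let
\[
X(y):=\int_{(t-\tau,t-\tau')\times\R^d}g_{t-s}(y-y')\,\chi(s,y,y')\,\eta(\d s\,\d y'),
\]
where $\chi$ is predictable and $\|\chi(s,y,y')\|_p\le\Gamma\ell(t-s)$. Then
\[
\big\||X|_{r,x}\big\|_p\lesssim\sqrt p\,\Gamma\,\ell(\tau)\,(\tau/r)^{1/6}.
\]
\end{lemma}

\begin{proof}
By BDG and Minkowski's inequality, the square of the left side is at most
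\[
Cp\,\Gamma^2\int_0^\tau\ell(s)^2I(s)\,\d s,\qquad I(s):=\int(g_{2s}*f)(h)\,\frac{g_{2r}(h)f(h)}{q'(r)}\,\d h.
\]
By \eqref{fbound}, the probability density $g_{2r}f/q'(r)$ gives mass $O(\lambda^{d-2})=O(\lambda)$ to the ball $\{\|h\|\le\lambda\sqrt r\}$ when $\lambda\le1$. Also $(g_{2s}*f)(h)\lesssim\min(s^{-1},1+\|h\|^{-2})$. Hence $I(s)\lesssim\lambda/s+1/(\lambda^2r)$. The choice $\lambda=(s/r)^{1/3}$ gives $I(s)\lesssim s^{-1}(s/r)^{1/3}$, and the lemma follows.
\end{proof}

\subsection{Scales}

An \emph{It\^o field} is a pair $(u,a)$ that satisfies \eqref{mild} on $[0,T]\times\R^d$, where $a$ is predictable, $|a|\le M$, and $u_0$ is now an $\cF_0$-measurable random field with
\begin{equation}\label{data}
\sup_x\|u_0(x)\|_p\le B\sqrt p\qquad\text{for all }p\ge2.
\end{equation}
A solution of \eqref{SHE}, restarted at any time in a bounded interval, is an It\^o field with a fixed $B$. We assume $T\le T_0$, where $T_0$ is a sufficiently small constant. No implied constant depends on $T$.

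For $z=(t,x)$ and $0\le r\le t$, let
\[
U_r(z):=\E[u(z)\mid\cF_{t-r}]=P_ru(t-r)(x).
\]
As $r$ decreases, this is a continuous martingale whose quadratic variation has density $|a(t-r)|^2_{r,x}\,q'(r)\le M^2q'(r)$. The usual $L^1$ bounds for increments of the heat kernel give
\begin{equation}\label{heat}
\|P_ru(s)(x)-P_{r'}u(s)(x')\|_p\lesssim\frac{|r-r'|^{1/2}+\|x-x'\|}{\sqrt{r\wedge r'}}\,\sup_y\|u(s,y)\|_p,
\end{equation}
and the supremum is $O(\sqrt p)$.

For integers $k$ we set
\begin{gather*}
\tau_k:=\e^{-k},\quad I_k:=[\tau_{k+1},\tau_k],\quad q_k:=q(\tau_k),\quad\Delta_k:=q_k-q_{k+1},\quad Y_k:=U_{\tau_k},\\
j_k:=\lceil\log^2k\rceil,\qquad k^\pm:=k\pm j_k,\qquad\D_k:=[2\tau_{k^-},T]\times\R^d.
\end{gather*}
Thus $q_k\asymp k^{1-\alpha}$ and $\Delta_k\asymp q_k/k$. We consider only those $k$ for which $\D_k$ is nonempty. They satisfy $k\ge\ell(T)$, so they are large. The sets $\D_k$ increase with $k$, and
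\begin{equation}\label{closure}
(t,x)\in\D_k,\quad0\le r\le2\tau_k,\quad y\in\R^d\quad\Longrightarrow\quad(t-r,y)\in\D_{k^+}.
\end{equation}
All statements at scale $k$ are meant uniformly on $\D_k$. If $z'=(t',x')$ and $0\le t-t'\le\tau_i\le t'$, then \eqref{heat} at $s=t'-\tau_i$ and BDG give
\begin{equation}\label{Yinc}
\|Y_i(z)-Y_i(z')\|_p\lesssim\sqrt{p/\tau_i}\,\left(|t-t'|^{1/2}+\|x-x'\|\right).
\end{equation}

For space-time functions $b,c$ and a point $z=(t,x)$, define
\[
\la b,c\ra_k:=\frac1{\Delta_k}\int_{I_k}\la b(t-r),c(t-r)\ra_{r,x}\,\d q(r),\qquad
\phi_k(r,y):=\frac{\mathbf 1_{I_k}(r)}{\Delta_k}\,g_r(y)\,(g_r*f)(y).
\]
The function $\phi_k$ is a probability density. With $*$ denoting space-time convolution,
\[
\la b,1\ra_k=(\phi_k*b)(z),\qquad|b|_k:=\la b,b\ra_k^{1/2}\le\cA_kb(z):=\left[(\phi_k*b^2)(z)\right]^{1/2}.
\]
By \eqref{q} and the derivative bounds for $g_r$, the measures $\partial_r\phi_n$ and $\nabla\phi_n$ have total variation $O(1/\tau_n)$ and $O(1/\sqrt{\tau_n})$. Also $\int\|y\|\phi_k\lesssim\sqrt{\tau_k}$. Therefore
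\begin{equation}\label{phi}
\|\phi_n*\phi_k-\phi_n\|_{L^1}\lesssim\e^{-(k-n)/2}\qquad\text{for }k\ge n.
\end{equation}

\subsection{Oscillation estimates}

We write $\cN_n$ for any nonnegative random field such that $\|\cN_n\|_p\le C_{p,L}\,\e^{-Ln}$ for all $p$ and $L$. For a sequence $b=(b_k)$ of nonnegative random fields, put
\[
[b]_n:=\Big(\frac1n\sum_{k=n}^{2n}b_k^2\Big)^{1/2}.
\]
We say that $b$ is \emph{small} if, for every $\mu\in(0,1/2)$, we have $[b]_n\le n^{-\mu}+\cN_n$ on $\D_n$. Sums and constant multiples of small sequences are small, and a small sequence satisfies
\begin{equation}\label{sum}
\sum_{k\ge n}\frac{b_k}k\lesssim\sum_{i\ge0}[b]_{2^in}\lesssim n^{-\mu}+\cN_n.
\end{equation}
If $\|b_k\|_p\lesssim\sqrt p\,k^{-2}$ for all $p$, then $b$ is small, by the resulting Gaussian tail bound.

We average over scales because we will need exceptional probabilities that are below every power of $\tau_n$. The oscillation at a single scale is not small to that accuracy.

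\begin{lemma}\label{lem:osc}
For every It\^o field, the following sequence is small:
\begin{align*}
\omega_k(z):=\frac{j_k}k&+q_k^{-1/2}\Big\{\sup_{r\in I_k}|U_r(z)-Y_k(z)|+\sum_{i\in\{k,k^+\}}\cA_k[Y_i-Y_k(z)](z)\Big\}\\
&+\sum_{i\le k^-:\ z\in\D_i}\cA_k[Y_i-Y_i(z)](z).
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{Yinc}, the last sum has $L^p$ norm $O(\sqrt p\,\e^{-j_k/2})$, so it is small.

For the middle term, put $s:=t-\tau_{k^-}$. If $z'=(t',y)$, $t-t'\in I_k$ and $i\in\{k,k^+\}$, then
\begin{equation}\label{three}
\begin{split}
Y_i(z')-Y_k(z)={}&[Y_i(z')-U_{t'-s}(z')]-[Y_k(z)-U_{t-s}(z)]\\
&+[P_{t'-s}u(s)(y)-P_{t-s}u(s)(x)].
\end{split}
\end{equation}
By \eqref{heat}, the third bracket contributes $O(\sqrt{p/q_k}\,\e^{-j_k/2})$ in $L^p$, which is small. The first two brackets, and $U_r(z)-Y_k(z)$, are martingale increments within the time interval $[s,t-\tau_{k+1}]$. Their quadratic variations are at most $M^2(q_{k^-}-q_{k^+})\lesssim q_kj_k/k$.

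Let $\zeta_k$ be the total contribution of these increments to $\omega_k$. It is $\cF_{t-\tau_{k+1}}$-measurable. The conditional BDG and Minkowski inequalities give a constant $c>0$ such that
\[
\E\left[\exp(ck\zeta_k^2/j_k)\mid\cF_{t-\tau_{k^-}}\right]\le2.
\]
Split $\{n,\dots,2n\}$ into residue classes modulo $j:=j_{2n}+1$. Condition successively within each class, and apply H\"older's inequality to the $j$ classes. This yields $\E\exp(cn^2[\zeta]_n^2/j^2)\le2^{n+1}$. If $\mu<1/2$, then $n^{2-2\mu}/j^2$ grows faster than $n$. Hence $\zeta$ is small.
\end{proof}

\section{The linearized equation}

Fix $\sigma\in\Sigma$ and an It\^o field. We do not assume that $a=\sigma(u)$. Sans-serif letters denote evaluation along the martingale. For instance,
\[
\sJ(r):=J_{q(r)}(U_r(z)),\qquad\sJ''(r):=J''_{q(r)}(U_r(z)),\qquad\sJ_k:=\sJ(\tau_k).
\]
The \emph{residual} at $z$, and its size at scale $k$, are
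\[
\rho(t-r,y):=a(t-r,y)-\sJ(r),\qquad R_k:=|\rho|_k\le2M.
\]
Note that $|a|_{r,x}^2-\sJ^2=\la2\sJ+\rho,\rho\ra_{r,x}$. It\^o's formula and \eqref{PDE} therefore give
\begin{equation}\label{Ito}
\sJ_{k+1}-\sJ_k=N_k+\theta_k,\qquad N_k:=\int_{I_k}\sJ'\,\d U,\qquad\theta_k:=\Delta_k\la\sJ''(\sJ+\tfrac12\rho),\rho\ra_k.
\end{equation}
Here and below, stochastic integrals run forward in time. Put $V_k:=k\Delta_k\sJ_k\sJ_k''$. By \eqref{J1}, there is a constant $K$ such that
\begin{equation}\label{theta}
|V_k|\le K,\qquad|\theta_k|\lesssim R_k/k,\qquad|k\theta_k-V_k\la\rho,1\ra_k|\lesssim(\omega_k+R_k)R_k.
\end{equation}

We will see that $\rho$ is close to $\sum_{i\ge k^+}\theta_i$. Thus \eqref{theta} is an approximate linear recursion for $\theta$, running from fine scales to coarse ones. Since $K$ can be large, absolute values are too crude for this recursion. The next result exploits the positive solution $H$ of the linearized equation in \eqref{PDE}. The point is that $C_0$ does not depend on $A$.

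\begin{proposition}\label{pr:linear}
Fix an integer $A\ge2$, and let $C_0:=1+(M/m)^3$. For each $n$ there is a random field $W$ on $\D_{n^+}$ such that $0\le W\le A^K$ and, on $\D_n$,
\begin{equation}\label{W}
\phi_n*W\le C_0+\frac{C_A}n\sum_{k=n^+}^{An}\phi_n*(\omega_k+R_k)+\cN_n.
\end{equation}
It has the following property. Let $\vartheta_k$ be any random fields on $\D_k$, and put
\[
\Theta_n:=\sum_{k\ge n}\vartheta_k,\qquad\Theta_n^*:=\sum_{k\ge n}|\vartheta_k|,\qquad s_k:=k\vartheta_k-V_k\,\phi_k*\Theta_{k^+}.
\]
If each $\Theta_n^*$ is bounded in $L^2(\P)$ on $\D_n$, then on $\D_n$,
\begin{equation}\label{linear}
\begin{split}
|\phi_n*\Theta_{n^+}|\le{}&\phi_n*(W\Theta^*_{An})+C_An^{-1/2}\,\pi_n*\Theta^*_{n^+}\\
&+\frac{C_A}n\sum_{k=n^+}^{An}\phi_n*\left(|s_k|+(\omega_k\wedge1)\,\cA_k\Theta^*_{k^+}\right).
\end{split}
\end{equation}
Here $\pi_n$ is a nonrandom probability measure on $[0,2\tau_n]\times\R^d$.
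\end{proposition}

\begin{proof}
For $n^+\le k\le An$ let $W_k:=\prod_{n^+\le i<k}(1+V_i/i)\in(0,A^K]$, and set $W:=W_{An}$.

\medskip\noindent\textbf{Step 1. The mean of the weight.}
It\^o's formula, \eqref{PDE} and \eqref{J1} give
\[
\sH_{k+1}-\sH_k=\int_{I_k}\sH'\,\d U-\frac{V_k}k\,\sH_k+O\Big(\frac{\omega_k+R_k}k\Big).
\]
Multiply by $W_{k+1}$, which is $\cF_{t-\tau_k}$-measurable, and sum over $n^+\le k<An$. We obtain
\[
W\sH_{An}\le\sH_{n^+}+X+\frac{C_A}n\sum_k(\omega_k+R_k),\qquad X:=\sum_kW_{k+1}\int_{I_k}\sH'\,\d U.
\]
By Lemma \ref{lem:dec}, $\|\phi_n*X\|_p\le\||X|_n\|_p\le C_A\sqrt p\,n\,\e^{-j_n/6}$ for all $p$. Hence $|\phi_n*X|\le m^2/M+\cN_n$. The two-sided bound on $H$ now yields \eqref{W}.

\medskip\noindent\textbf{Step 2. Summation by parts.}
Put $G_k:=W_kV_k$. By the definition of $s_k$,
\[
W_k\Theta_k-W_{k+1}\Theta_{k+1}=\frac1k\Big\{W_ks_k-G_k\sum_{k<i<k^+}\vartheta_i+G_k\left(\phi_k*\Theta_{k^+}-\Theta_{k^+}\right)\Big\}.
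\]
Sum over $n^+\le k<An$ and convolve with $\phi_n$, using \eqref{closure}. The left side becomes $\phi_n*\Theta_{n^+}-\phi_n*(W\Theta_{An})$. The first term in braces gives the $|s_k|$ term of \eqref{linear}. The second contributes at most $C_A(j_{An}/n)\,\phi_n*\Theta^*_{n^+}$.

At a point $z'$, the third term equals
\begin{equation}\label{comm}
\left[\phi_k*(G_k\Theta_{k^+})-G_k\Theta_{k^+}\right](z')+\int\phi_k(h)\left[G_k(z')-G_k(z'-h)\right]\Theta_{k^+}(z'-h)\,\d h.
\end{equation}
After convolution with $\phi_n$, the first bracket is bounded by $C_A|\phi_n*\phi_k-\phi_n|*\Theta^*_{n^+}$. By \eqref{phi}, the measure
\[
(j_{An}/n)\,\phi_n+\sum_{k\ge n^+}|\phi_n*\phi_k-\phi_n|
\]
has mass at most $C_An^{-1/2}$. We let $\pi_n$ be its normalization.

It remains to bound the integral in \eqref{comm}. By \eqref{J1},
\[
|V_i(z')-V_i(z'')|\lesssim1\wedge\left(q_i^{-1/2}|Y_i(z')-Y_i(z'')|\right).
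\]
Use the bound $1$ for $k^-<i<k$, and the other bound for the remaining $i$. Since $i^{-1}q_i^{-1/2}\lesssim1$,
\[
|G_k(z')-G_k(z'')|\le C_A\Big\{q_k^{-1/2}|Y_k(z')-Y_k(z'')|+\frac{j_k}k+\sum_{n^+\le i\le k^-}|Y_i(z')-Y_i(z'')|\Big\}.
\]
Also $|G_k|\le C_A$. By the Cauchy--Schwarz inequality, the integral is at most $C_A(\omega_k\wedge1)\cA_k\Theta^*_{k^+}$ in absolute value. This proves \eqref{linear}.
\end{proof}

\section{Local linearization}

Let $\nu\in(0,1/4]$. We say that an It\^o field is \emph{$\sigma$-admissible with exponent $\nu$} if
\begin{equation}\label{adm}
\sup_n\ n^{2\nu}\sup_{\D_n}\|[R]_n\|_p<\infty\qquad\text{for every }p.
\end{equation}
This is a purely qualitative condition. Our estimates will depend on $\nu$, but not on the size of these suprema.

\begin{lemma}\label{lem:adm}
{\rm(a)} If $\sigma$ is H\"older continuous of order $\gamma\le1$, then every It\^o field with $a=\sigma(u)$ is $\sigma$-admissible with exponent $\gamma(\alpha-1)/4$.

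{\rm(b)} A tame solution, restarted at any positive time, is $\sigma$-admissible with an exponent that depends only on $\alpha$ and $\beta$.
\end{lemma}

\begin{proof}
(a) By Lemma \ref{lem:J}, $|\rho(z')|\le C_\sigma(|u(z')-U_r(z)|^\gamma+q(r)^{\gamma/2})$ for $z'=(t-r,y)$. Hence
\[
R_k\le C_\sigma q_k^{\gamma/2}\left(1+\omega_k+q_k^{-1/2}\cA_k[u-Y_k]\right).
\]
Since $\|u-Y_k\|_p\lesssim\sqrt{q_k}$, Lemma \ref{lem:osc} gives $\|[R]_n\|_p=O(q_n^{\gamma/2})$.

(b) Decreasing $\beta$ if necessary, write $\beta=(\alpha-1)/2+2\nu$. Fix $z\in\D_n$. For $r\le\tau_n$ let
\[
\bar Z_r:=\E[Z(z)\mid\cF_{t-r}],\qquad\bar U_r:=\Phi_{q(r)}\left(w(t-\tau_n,x)+\bar Z_r\right).
\]
Then $\bar U$ is a martingale, and $\d\bar U=J_{q(r)}(\bar U_r)\,\d\bar Z$. Because $u=\Phi(w+Z)$, condition \eqref{tame} gives $\|U_0-\bar U_0\|_p=O(\sqrt{q_n}\,n^{-2\nu})$. By Doob's inequality and BDG, the same bound holds for the $L^p$ norms of
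\[
\sup_{r\le\tau_n}|U_r-\bar U_r|\qquad\text{and}\qquad\Big(\int_0^{\tau_n}\left|a(t-r)-J_{q(r)}(\bar U_r)\right|_{r,x}^2\,\d q(r)\Big)^{1/2}.
\]
For $r\in[\tau_{2n+1},\tau_n]$, the function $J_{q(r)}$ has Lipschitz constant $O(q_n^{-1/2})$. Also $\Delta_k\asymp q_n/n$ for $n\le k\le2n$. Therefore $\|[R]_n\|_p=O(n^{-2\nu})$.
\end{proof}

From now on, $\Theta_n$ and $\Theta_n^*$ are formed from the sequence $\theta$ of \eqref{Ito}. Suppose that the field is admissible. Then $\|\Theta_n^*\|_p=O(n^{-2\nu})$ by \eqref{theta}. By \eqref{Ito}, the martingale $\sum_kN_k$ is bounded in every $L^p$. Thus $\sJ_k$ converges, almost surely and in $L^p$, to a predictable field.

This limit equals $a$ for $\d z\,\d\P$-almost every point. Indeed, $|\phi_k*a-\sJ_k|\le R_k+C\omega_k$, the right side tends to zero after averaging over $n\le k\le2n$, and $\phi_k*a\to a$ locally in $L^2(\d z\,\d\P)$. We may therefore replace $a$ by the limit without changing $u$ or $R$. With $N_{\ge n}:=\sum_{k\ge n}N_k$, we then have
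\begin{equation}\label{expansion}
a=\sJ_n+N_{\ge n}+\Theta_n\qquad\text{on }\D_n.
\end{equation}

\begin{proposition}\label{pr:small}
If an It\^o field is $\sigma$-admissible with exponent $\nu$, then $R$ is small. The constants depend neither on $\sigma\in\Sigma$ nor on the suprema in \eqref{adm}.
\end{proposition}

\begin{proof}
\textbf{Step 1. Closing the recursion.}
Lemma \ref{lem:dec}, applied to partial sums, gives $\||N_{\ge k^+}|_k\|_p\lesssim\sqrt p\,k\,\e^{-j_k/6}$. Hence $\omega_k':=\omega_k+|N_{\ge k^+}|_k$ is small. By \eqref{expansion}, for $z'=(t-r,y)$ with $r\in I_k$,
\begin{equation}\label{rho}
\rho(z')-\Theta_{k^+}(z')=\left[\sJ_{k^+}(z')-\sJ(r)\right]+N_{\ge k^+}(z').
\end{equation}
So $|\rho-\Theta_{k^+}|_k\lesssim\omega_k'$, by \eqref{J1}. Let $s_k$ be as in Proposition \ref{pr:linear}, with $\vartheta=\theta$. Then \eqref{theta} gives
\begin{equation}\label{Rs}
R_k\le\cA_k\Theta^*_{k^+}+C\omega_k',\qquad|s_k|\lesssim\omega_k'+R_k^2.
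\end{equation}

\medskip\noindent\textbf{Step 2. The excess over a threshold.}
Fix $\nu\le\mu<\mu'<1/2$ and $c\in(0,1]$. Define
\[
h_n:=cn^{-\nu}+n^{-\mu},\qquad\cE_n:=(\Theta_n^*-h_n)_+,\qquad e_n:=\sup_{\D_n}\|\cE_n\|_2.
\]
We have $\cE_n\le\Theta_n^*(\Theta_n^*/h_n)^{p-1}$ for every $p$. So admissibility implies that $e_n$ decays faster than every power of $n$. This is the only further use of \eqref{adm}. All constants below are independent of $c$.

Let $\hat\cE_k:=\cA_k\cE_{k^+}$. Then $\|\hat\cE_k\|_2\le e_{k^+}$ and $\cA_k\Theta^*_{k^+}\le h_k+\hat\cE_k$. Because $R_k\le2M$, \eqref{Rs} implies that
\[
R_k\le h_k+\hat\cE_k+C\omega_k',\qquad|s_k|+(\omega_k\wedge1)\cA_k\Theta^*_{k^+}\lesssim h_k^2+\hat\cE_k+\omega_k'.
\]
Insert these bounds, and $\Theta^*_k\le h_k+\cE_k$, into \eqref{W} and \eqref{linear}. Apply \eqref{sum} to $\omega'$ with exponent $\mu'$. The result is
\[
|\phi_n*\Theta_{n^+}|\le C_0h_{An}+C_A(h_n^2+n^{-\mu'})+X_n,
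\]
where, for every $L$,
\[
\|X_n\|_2\le C_A\Big(e_{An}+e_{n^+}+\frac1n\sum_{k=n^+}^{An}e_{k^+}\Big)+C_{A,L}\,\e^{-Ln}.
\]
Now substitute this into
\begin{equation}\label{back}
\Theta_n^*\le\sum_{k\ge n}\frac1k\left(K|\phi_k*\Theta_{k^+}|+|s_k|\right).
\end{equation}
We have $\sum_{k\ge n}h_{Ak}/k\le2A^{-\nu}h_n/\nu$. Choose $A$ so that $2KC_0A^{-\nu}/\nu\le1/2$. The other nonrandom terms add up to $O(h_n^2+n^{-\mu'})$. This is at most $h_n/2$ for $n\ge n_1$, where $n_1$ does not depend on $c$. Thus only the random terms contribute to $\cE_n$. The map $k\mapsto k^+$ is injective and $k<k^+\le2k$, so exchanging the order of summation gives a constant $K'$ such that
\begin{equation}\label{Volterra}
e_n\le K'\sum_{k>n}\frac{e_k}k+C_L\,\e^{-Ln}\qquad\text{for }n\ge n_1.
\end{equation}

\medskip\noindent\textbf{Step 3. Conclusion of proof.}
Let $S_n:=\sum_{k>n}e_k/k$. By \eqref{Volterra}, $S_{n-1}\le(1+K'/n)S_n+C_L\e^{-Ln}$. Hence, for $n'>n\ge n_1$,
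\[
S_n\le(n'/n)^{K'}S_{n'}+C_L\sum_{k>n}(k/n)^{K'}\e^{-Lk}.
\]
The first term vanishes as $n'\to\infty$. Therefore $e_n\le C_L\e^{-Ln}$, uniformly in $c$. Let $c\downarrow0$ to obtain $\|(\Theta_n^*-n^{-\mu})_+\|_2\le C_L\e^{-Ln}$ for $n\ge n_1$.

By \eqref{Rs}, it follows that $\|([R]_n-Cn^{-\mu})_+\|_2\le C_L\e^{-Ln}$. Since $R$ is bounded, this extends to all $L^p$ norms and to $n<n_1$. As $\mu$ is arbitrarily close to $1/2$, the sequence $R$ is small.
\end{proof}

Let $Z_n(z):=\E[Z(z)\mid\cF_{t-\tau_n}]$ and $w_n:=\sF_n-Z_n$. Apply It\^o's formula to $\sF$, and use the identity $\sF'a=1+\rho/\sJ$. This gives
\begin{equation}\label{Lamperti}
\begin{split}
(w-w_n)(z)={}&\int_{(t-\tau_n,t)\times\R^d}g_{t-s}(x-y)\,\frac{\rho(s,y)}{\sJ(t-s)}\,\eta(\d s\,\d y)\\
&+\sum_{k\ge n}\Delta_k\la\sF''(\sJ+\tfrac12\rho),\rho\ra_k.
\end{split}
\end{equation}

\begin{corollary}\label{cor:w}
Under the hypothesis of Proposition \ref{pr:small}, for all $\mu<1/2$, $p$ and $L$,
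\[
\|w-w_n\|_p\lesssim\sqrt{q_n}\,n^{-\mu}\quad\text{and}\quad\P\left\{|w-w_n|>n^{-(\alpha-1)/4}\right\}\lesssim\e^{-Ln}\qquad\text{on }\D_n.
\]
\end{corollary}

\begin{proof}
Let $S:=\sum_{i\ge0}[R]_{2^in}$, so that $S\lesssim n^{-\mu}+\cN_n$. The stochastic integral in \eqref{Lamperti} has quadratic variation $O(q_nS^2)$, and the sum is $O(\sqrt{q_n}\,S)$. The first bound follows from BDG. The second follows from the exponential martingale inequality, once $\mu$ is chosen so that $2\mu+(\alpha-1)/2>1$.
\end{proof}

\section{Stability for short times}

\begin{proposition}\label{pr:short}
Let $(u,a)$ and $(\tilde u,\tilde a)$ be It\^o fields with the same noise and the same initial data. Suppose that they are admissible with exponent $\nu$, for $\sigma$ and $\tilde\sigma$ respectively, and let $\varepsilon:=\dist(\sigma,\tilde\sigma)$. For every $\Lambda\ge2$ there are positive constants $C$ and $T_1$, depending only on $(\Lambda,\nu,d,f,m,M,B)$, such that
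\[
\sup_{t\le T}\sup_{x\in\R^d}\|u(t,x)-\tilde u(t,x)\|_2\le C(\varepsilon+T^\Lambda)\qquad\text{whenever }T\le T_1.
\]
\end{proposition}

\begin{proof}
Let $\kappa:=(2-\alpha)/4$ and fix $\mu\in(\alpha/4,1/2)$. This is possible because $\alpha<2$, and it ensures that
\begin{equation}\label{gain}
n^{-\mu}q_n^{-1/2}=o(n^{-\kappa}).
\end{equation}
Choose an integer $A\ge2$ with $4K(C_0+1)A^{-\kappa}/\kappa\le1/2$. Then choose $p\ge2$ with $A^{K/p}\le2$.

Write $\delta X:=X-\tilde X$ for any quantity $X$. Let $\Xi_n:=\delta\Theta_n$ and $\Xi_n^*:=\sum_{k\ge n}|\delta\theta_k|$, and define
\[
\ba:=\varepsilon+T^\Lambda+\sup_{t\le T,\,x}\|\delta u(t,x)\|_p,\qquad\bb:=\sup_n\,n^\kappa\sup_{\D_n}\|\Xi_n^*\|_p,\qquad\bc:=\ba+\bb.
\]
By Proposition \ref{pr:small}, $R$ and $\tilde R$ are small. In particular $\|\Xi^*_n\|_{2p}\lesssim n^{-\mu}$, and $\bc<\infty$. Below, $o(1)$ denotes a nonrandom quantity that tends to zero with $T$, uniformly over the fields and the scales. Recall that every scale satisfies $n\ge\ell(T)$.

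Since $\e^{-\Lambda n}\le\ba$, we have $\|\cN_n\|_{2p}\lesssim\ba/n$. Consequently, if $b$ is small and $\|X\|_{2p}\lesssim1$, then
\begin{equation}\label{product}
\|X[b]_n\|_p\le n^{-\mu}\|X\|_p+C\ba/n.
\end{equation}
This applies in particular to
\[
D(z):=\sup_r|\delta U_r(z)|+\varepsilon\Big(1+\sup_rU_r(z)^2\Big),
\]
and Doob's inequality gives $\|D\|_p\lesssim\ba$.

\medskip\noindent\textbf{Step 1. A crude bound for $\delta a$.}
Let $L:=2\Lambda+1$, $0<r\le T$ and $r^L\le s\le T$. Put $i:=\lceil10L\,\ell(r)\rceil$, so that $\{s\}\times\R^d\subset\D_i$ and $q_i\asymp q(r)$. By \eqref{expansion}, $\delta a(s)=b+b'$, where $b:=\delta\sJ_i+\Xi_i$ and $b':=\delta N_{\ge i}$. Apply \eqref{J2} to $\delta\sJ_i$, and Lemma \ref{lem:dec} to $N_{\ge i}$ and $\tilde N_{\ge i}$ separately. This gives
\begin{equation}\label{split}
\sup_y\|b(y)\|_p\lesssim q(r)^{-1/2}\,\bc,\qquad\sup_x\big\||b'|_{r,x}\big\|_p\lesssim r^L.
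\end{equation}
Hence $\||\delta a(s)|_{r,x}\|_p\lesssim q(r)^{-1/2}\bc$. By BDG, for $0<r_1<r_2\le t$,
\begin{equation}\label{dU}
\|\delta U_{r_1}(z)-\delta U_{r_2}(z)\|_p\lesssim\bc\,\sqrt{\log\frac{q(r_2)}{q(r_1)}}+T^\Lambda\,\mathbf 1_{\{r_2>t/2\}}.
\end{equation}
The last term accounts for the times $s<(t-s)^L$. Their contribution to the quadratic variation is $O(t^{L-1})$, because $|\delta a|\le2M$.

\medskip\noindent\textbf{Step 2. The difference of the residuals.}
Let $Q_k:=|\delta\rho|_k\le4M$ and $Q_k':=|\delta\rho-\Xi_{k^+}|_k$. We claim that
\begin{equation}\label{Q}
\|[Q']_n\|_p\le o(1)\,n^{-\kappa}\bc,\qquad\|[Q]_n\|_p\lesssim n^{-\kappa}\bc.
\end{equation}
The second bound follows from the first, because $Q_k\le Q_k'+\cA_k\Xi^*_{k^+}$. To prove the first, we estimate the differences of the two terms on the right of \eqref{rho}.

The stochastic integral $\delta N_{\ge k^+}(t',y)$ has integrand $(\delta\sJ')\tilde a+\sJ'b+\sJ'b'$. Here $\delta a(s)$ is split as in Step 1, with $r=t'-s\le s$. By \eqref{J2} and \eqref{split}, the first two terms have $L^p$ norm $O(\bc/q(r))=O(\bc\,\ell(r))$. By Lemma \ref{lem:dec}, they contribute $O(\bc\,k\,\e^{-j_k/6})$ to $\||\delta N_{\ge k^+}|_k\|_p$. The third term contributes $O(\tau_k^L)$, by BDG at each point $(t',y)$. Altogether,
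\[
\big\||\delta N_{\ge k^+}|_k\big\|_p\lesssim\bc/k.
\]

Next let $z'=(t-r,y)$ with $r\in I_k$, and put $h:=Y_{k^+}(z')-U_r(z)$. Then
\[
\delta[\sJ_{k^+}(z')-\sJ(r)]=J_{q_{k^+}}(U_r+h)-J_{q(r)}(U_r)-\tilde J_{q_{k^+}}(\tilde U_r+\tilde h)+\tilde J_{q(r)}(\tilde U_r).
\]
Replace $\tilde h$ by $h$, using \eqref{J1}. Then apply \eqref{J2} to the first derivatives of the function $(v,h')\mapsto J_v(U_r+h')-\tilde J_v(\tilde U_r+h')$. We find that
\[
\left|\delta[\sJ_{k^+}(z')-\sJ(r)]\right|\lesssim q_k^{-1/2}\left\{|\delta h|+\left(D(z)+\varepsilon h^2\right)\left(q_k^{-1/2}|h|+j_k/k\right)\right\}.
\]
Take the $L^2(\phi_k)$ norm in $z'$ of the expression in braces. By the decomposition \eqref{three}, together with \eqref{dU} and \eqref{heat} applied to $\delta u$, the term $|\delta h|$ contributes $O(\bc\sqrt{j_k/k})$ in $L^p(\P)$. The same decomposition shows that $h$ is $O(\sqrt{q_kj_k/k})$ in every moment norm of $\phi_k\otimes\P$. So the terms with $\varepsilon h^2$ contribute $O(\varepsilon\sqrt{j_k/k})$. What remains is $O(D\omega_k)$, to which \eqref{product} applies. Thus $\|[Q']_n\|_p\lesssim q_n^{-1/2}n^{-\mu}\bc$, and \eqref{gain} proves the claim.

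\medskip\noindent\textbf{Step 3. An estimate for $\bb$.}
We apply Proposition \ref{pr:linear} with $\vartheta_k=\delta\theta_k$, using the weights of the field $(u,a)$. By \eqref{Ito},
\[
\frac{\delta\theta_k}{\Delta_k}=\la\sJ\sJ'',\delta\rho\ra_k+\la\delta(\sJ\sJ''),\tilde\rho\ra_k+\tfrac12\la\sJ''(\rho+\tilde\rho),\delta\rho\ra_k+\tfrac12\la(\delta\sJ'')\tilde\rho,\tilde\rho\ra_k.
\]
Therefore $s_k=k\,\delta\theta_k-V_k\,\phi_k*\Xi_{k^+}$ satisfies
\[
|s_k|\lesssim Q_k'+(\omega_k+R_k+\tilde R_k)Q_k+q_k^{-1/2}D\tilde R_k.
\]
The Cauchy--Schwarz inequality in $k$, followed by \eqref{product}, \eqref{Q} and \eqref{gain}, gives
\begin{equation}\label{sources}
\Big\|\frac1n\sum_{k=n}^{2n}\left(|s_k|+\omega_k\,\cA_k\Xi^*_{k^+}\right)\Big\|_p\le o(1)\,n^{-\kappa}\bc.
\end{equation}
Since $\omega$ and $R$ are small, \eqref{W} shows that $\phi_n*W\le C_0+1+\cN_n$. By H\"older's inequality and the choice of $p$,
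\[
\phi_n*(W\Xi^*_{An})\le(\phi_n*W)^{1-1/p}\left(A^K\phi_n*(\Xi^*_{An})^p\right)^{1/p}\le2(C_0+1+\cN_n)\left(\phi_n*(\Xi^*_{An})^p\right)^{1/p}.
\]
Hence \eqref{linear} yields
\[
\|\phi_n*\Xi_{n^+}\|_p\le\left[2(C_0+1)A^{-\kappa}\bb+o(1)\bc\right]n^{-\kappa}.
\]
Insert this and \eqref{sources} into the analogue of \eqref{back} for $\Xi$. Since $\sum_{k\ge n}k^{-1-\kappa}\le2n^{-\kappa}/\kappa$, the choice of $A$ gives $\bb\le\frac12\bb+o(1)\bc$. That is,
\begin{equation}\label{b}
\bb\le o(1)\,\bc.
\end{equation}

\medskip\noindent\textbf{Step 4. An estimate for $\ba$.}
Fix $z=(t,x)$ with $0<t\le T$, and let $n$ be the smallest index such that $z\in\D_n$. Then $0\le n-\ell(t)\lesssim j_n$, so that $\log(q(t)/q_n)=o(1)$. The initial data agree, so $\delta U_t(z)=0$. By \eqref{dU} and \eqref{J3},
\[
\|\delta w_n\|_p=\|\delta\sF_n\|_p\le C(\varepsilon+T^\Lambda)+o(1)\bc.
\]
Now subtract the two versions of \eqref{Lamperti}. With $Q_k'':=Q_k+q_k^{-1/2}D\tilde R_k$, Lemma \ref{lem:J} gives
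\[
|\delta(\rho/\sJ)|_k\lesssim Q_k'',\qquad\left|\delta\la\sF''(\sJ+\tfrac12\rho),\rho\ra_k\right|\lesssim q_k^{-1/2}Q_k''.
\]
By \eqref{Q} and \eqref{product}, $\|[Q'']_{n'}\|_p\lesssim(n')^{-\kappa}\bc$ for every $n'\ge n$. BDG and summation over dyadic blocks then give $\|\delta w-\delta w_n\|_p\lesssim\sqrt{q_n}\,n^{-\kappa}\bc$.

Finally, $\delta w=F(u)-\tilde F(\tilde u)$, and so $|\delta u|\le M|\delta w|+M\varepsilon(1+u^2)$. We conclude that
\[
\ba\le C(\varepsilon+T^\Lambda)+o(1)\bc.
\]
Add \eqref{b} to this inequality. If $T_1$ is small enough, then $\bc\le2C(\varepsilon+T^\Lambda)$.
\end{proof}

\section{Proof of Theorems \ref{th:main}, \ref{th:stab} and \ref{th:structure}}

We use the weak comparison principle of Chen and Huang \cite[Theorem 1.1]{CH}, in the following form. Assume Dalang's condition, let $\sigma$ be Lipschitz continuous, and let $v_0\le v_0'$ be initial functions that are integrable against every Gaussian density. Then the corresponding solutions satisfy $v(t,x)\le v'(t,x)$ a.s., for each $(t,x)$.

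If the initial functions are not ordered, then both solutions lie between the solutions that start from $v_0\wedge v_0'$ and from $v_0\vee v_0'$. Taking expectations gives
\begin{equation}\label{L1}
\E|v(t,x)-v'(t,x)|\le P_t\left(\E|v_0-v_0'|\right)(x).
\end{equation}
Conditioning on $\cF_0$ extends this to random data that satisfy \eqref{data}. The Lipschitz constant does not appear in \eqref{L1}.

\begin{lemma}\label{lem:global}
Let $u$ solve \eqref{SHE} with $\sigma\in\Sigma$. Suppose that $u$, restarted at any positive time, is $\sigma$-admissible with exponent $\nu$. Let $\tilde u$ solve \eqref{SHE} with the same noise and a Lipschitz coefficient $\tilde\sigma\in\Sigma$. Then, for all $\lambda\in(0,1)$ and $t_1>0$,
\[
\sup_{t\le t_1}\sup_x\E|u(t,x)-\tilde u(t,x)|\le C\dist(\sigma,\tilde\sigma)^\lambda,
\]
where $C$ depends only on $(\lambda,\nu,t_1,d,f,m,M,\sup|u_0|)$.
\end{lemma}

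\begin{proof}
Let $\varepsilon:=\dist(\sigma,\tilde\sigma)$, and choose $\Lambda\ge2$ with $1-1/\Lambda\ge\lambda$. Let $T\le T_1$ and $0<s_0<t$. Choose $s_0<s_1<\dots<s_l=t$ with steps of length at most $T$ and with $l\le1+t_1/T$.

Let $v^i$ solve the $\tilde\sigma$-equation after time $s_i$, starting from $u(s_i)$. It is $\tilde\sigma$-admissible with exponent $(\alpha-1)/4$, by Lemma \ref{lem:adm}(a). By \eqref{L1} and Proposition \ref{pr:short},
\[
\E|v^{i+1}(t,x)-v^i(t,x)|\le\sup_y\E|u(s_{i+1},y)-v^i(s_{i+1},y)|\le C(\varepsilon+T^\Lambda).
\]
Also $v^l(t)=u(t)$, and $\E|v^0(t,x)-\tilde u(t,x)|\le2M\sqrt{q(s_0)}$ by \eqref{L1}. Sum over $i$ and let $s_0\downarrow0$ to see that
\[
\E|u(t,x)-\tilde u(t,x)|\le C(1+t_1/T)(\varepsilon+T^\Lambda).
\]
Take $T=T_1\wedge\varepsilon^{1/\Lambda}$, or let $T\downarrow0$ if $\varepsilon=0$.
\end{proof}

\begin{lemma}\label{lem:reg}
Let $u$ be as in Lemma \ref{lem:global}, and let $0<t_0<t_1$. Then:
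\begin{enumerate}
\item[\rm(a)] \eqref{tame} holds for every $\beta<\alpha/2$;
\item[\rm(b)] $u(t,x)$ has a density that is bounded uniformly in $t\in[t_0,t_1]$ and $x\in\R^d$;
\item[\rm(c)] $w$ has a continuous modification on $(0,\infty)\times\R^d$.
\end{enumerate}
For fixed $\nu$, the bounds in {\rm(a)} and {\rm(b)} are uniform in $\sigma\in\Sigma$.
\end{lemma}

\begin{proof}
Restart $u$ at time $t-\min(t_0/2,T_0)$. This shows that the bounds of Corollary \ref{cor:w} hold on $[t_0,t_1+1]\times\R^d$ for all large $n$. Suppose that $|t-t'|+\|x-x'\|^2\le\e^{-2n}$. Then \eqref{Yinc}, applied to $u$ and to $Z$, gives $\|w_n(z)-w_n(z')\|_p\lesssim\sqrt p\,\e^{-n/2}$. Therefore
\[
\|w(z)-w(z')\|_p\lesssim n^{-(\alpha-1)/2-\mu},\qquad\P\left\{|w(z)-w(z')|>3n^{-(\alpha-1)/4}\right\}\lesssim\e^{-Ln}.
\]
The first bound proves (a).

For (c), fix a compact box. Take nested grids in it such that, at level $i$, each point and its parent satisfy the above distance condition with $n=2^i$. The grid at level $i$ needs only $\e^{O(n)}$ points, and $L$ is arbitrary. By the Borel--Cantelli lemma, for all large $i$ we have $|w(z)-w(z')|\le3n^{-(\alpha-1)/4}$ for all pairs of level-$i$ points that satisfy the distance condition. These bounds are summable in $i$, so chaining shows that $w$ is uniformly continuous on the union of the grids. As $w$ is continuous in probability, the continuous extension is a modification.

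For (b) we use the argument of Fournier and Printems \cite{FP}. Write
\[
F(u)=\sF_n+(Z-Z_n)+(w-w_n).
\]
The second term is Gaussian with variance $q_n$, and is independent of the first. Since $\alpha<2$, we can choose $\mu\in((\alpha-1)/2,1/2)$. Then $\E|w-w_n|\lesssim q_n^{1+c}$ for some $c>0$, and
\[
\left|\E\,\e^{\mathrm i\zeta F(u(z))}\right|\le\e^{-\zeta^2q_n/2}+C|\zeta|\,q_n^{1+c}.
\]
For large $|\zeta|$, choose $n$ with $q_n\asymp\zeta^{-2}\log^2|\zeta|$. The right side is then $O(|\zeta|^{-1-c})$, which is integrable. Hence $F(u(z))$ has a bounded density. So does $u(z)$, because $F$ is bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\sigma_i\in\Sigma$ be standard mollifications of $\sigma$. Then $\sigma_i\to\sigma$ a.e., and so $\dist(\sigma_i,\sigma)\to0$. Let $u_i$ be Dalang's solution for $\sigma_i$. By Lemma \ref{lem:adm}(a), each $u_i$ satisfies the hypothesis of Lemma \ref{lem:global} with the same exponent $(\alpha-1)/4$.

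By that lemma, $(u_i)$ is Cauchy in $L^1(\P)$, uniformly on $[0,t_1]\times\R^d$ for every $t_1$. Its moments are uniformly bounded, so it is Cauchy in every $L^p(\P)$. The limit $u^\sigma$ has a version that is predictable for the filtration of $\eta$. The uniform bounds of Lemma \ref{lem:reg}(a) and (b) pass to the limit. Thus $u^\sigma$ satisfies \eqref{tame}, and $u^\sigma(z)$ has a bounded density when $t>0$.

We check that $u^\sigma$ is a solution. At a fixed point $z$ with $t>0$, and for any $l$,
\[
\E|\sigma_i(u_i)-\sigma(u^\sigma)|\le\E|(\sigma_i-\sigma_l)(u_i)|+\E|\sigma_l(u_i)-\sigma_l(u^\sigma)|+\E|(\sigma_l-\sigma)(u^\sigma)|.
\]
Let $i\to\infty$, and then $l\to\infty$. The laws are tight and have uniformly bounded densities, so all three terms vanish. By dominated convergence and the It\^o isometry, we may pass to the limit in \eqref{mild}. Hence $u^\sigma$ is a tame strong solution.

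Now let $u$ be any tame solution. By Lemmas \ref{lem:adm}(b) and \ref{lem:global}, $\E|u(z)-u_i(z)|\to0$. Therefore $u(z)=u^\sigma(z)$ a.s., for every $z$. Finally, if $\sigma$ is H\"older continuous, then every solution is tame by Lemmas \ref{lem:adm}(a) and \ref{lem:reg}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:stab}]
Apply Lemma \ref{lem:global} to mollifications of $\sigma$ and $\tilde\sigma$, with $\nu=(\alpha-1)/4$, and pass to the limit. For the second assertion, observe that $\dist(\sigma_\varepsilon,\bar\sigma)\le\varepsilon/m$ and that $u^{\bar\sigma}(t)=P_tu_0+\bar\sigma Z(t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:structure}]
The solution $u^\sigma$ is tame. By Lemma \ref{lem:adm}(b), parts (b) and (c) of Lemma \ref{lem:reg} apply to it.
\end{proof}

\end{document}
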